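\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\def\Z{\mathbb Z}
\def\G{\Gamma}
\def\wh{\widehat}
\def\ssm{\smallsetminus}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Mapping class groups are not profinitely rigid]{Mapping class groups and $\Out(F_n)$ are not profinitely rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
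Let $\G$ be the mapping class group of a closed orientable surface of genus at least $7$, or $\Aut(F_n)$ or $\Out(F_n)$ with $n\ge4$. We construct a finitely generated subgroup $P<\G$ of infinite index, not isomorphic to $\G$, whose inclusion induces an isomorphism of profinite completions. When the genus or rank is large, no algorithm can recognise which finitely generated subgroups have the last property.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated, residually finite group $\G$ is \emph{profinitely rigid} if no other such group, up to isomorphism, has profinite completion isomorphic to $\wh\G$. Some arithmetic Kleinian groups have this property \cite{BMRS}; see \cite{Reid,Br} for surveys. A particularly strong way for it to fail is for $\G$ to contain a finitely generated subgroup $P\not\cong\G$ such that the natural map $\wh P\to\wh\G$ is an isomorphism. The mapping class group $\Mod(S_g)$ of the closed orientable surface of genus $g$ is residually finite, and so are the groups $\Aut(F_n)$ and $\Out(F_n)$ of automorphisms and outer automorphisms of a free group \cite{Gr,Ba}. This leads to a basic question: \emph{are these groups determined by their finite quotients?}

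Outside a few low-dimensional cases, which we do not treat, the answer is no.

\begin{thmA}\label{t:main}
Let $\G$ be $\Mod(S_g)$ with $g\ge7$, or $\Aut(F_n)$ or $\Out(F_n)$ with $n\ge4$. There is a finitely generated subgroup $P<\G$ such that:
\begin{enumerate}
\item the inclusion induces an isomorphism $\wh P\to\wh\G$;
\item $P$ has infinite index in $\G$; and
\item $P$ is not isomorphic to $\G$.
\end{enumerate}
In particular, $\G$ is not profinitely rigid.
\end{thmA}

The proof needs no description of $\wh\G$, and makes no use of the congruence subgroup property. We do not know whether our subgroups are finitely presented.

The subgroup $P$ fixes a homomorphism from the surface group or free group onto an infinite group $Q$ that has no non-trivial finite quotients. One can think of it as a congruence subgroup whose level is invisible in finite groups. The precise statement is as follows.

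\begin{thmA}\label{t:tech}
Let $Q$ be a finitely presented group with $H_2(Q,\Z)=0$. Suppose that either
\begin{itemize}
\item[(a)] $Q$ is generated by $2k\geq 2$ elements, $g\ge4k+3$, $\pi=\pi_1S_g$ and $\G=\Mod(S_g)$; or
\item[(b)] $n\ge4$, there is an $n$-tuple in $Q$ any $n-2$ entries of which generate $Q$, $\pi=F_n$, and $\G$ is $\Aut(F_n)$ or $\Out(F_n)$.
\end{itemize}
Then there are an epimorphism $\rho:\pi\to Q$ and a finitely generated subgroup $P<\G$ such that:
\begin{enumerate}
\item $P$ fixes $\rho$ (up to conjugation in $Q$, if $\G$ is $\Mod(S_g)$ or $\Out(F_n)$);
\item for each epimorphism $q:Q\to R$, the $\G$-orbit of $\ker(q\circ\rho)$ has at least $|R|$ elements; and
\item if $\wh Q=1$, then $\wh P\to\wh\G$ is an isomorphism.
\end{enumerate}
Generators of $P$ can be computed from a finite presentation of $Q$ and the given generators.
\end{thmA}

Bridson and Wilton \cite{BW} proved that one cannot decide whether an inclusion of finitely presented, residually finite groups induces an isomorphism of profinite completions. Applying Theorem \ref{t:tech} to the groups $Q$ constructed in their paper, we obtain a counterpart for finitely generated subgroups of a single classical group.

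\begin{thmA}\label{t:alg}
Let $\G$ be $\Mod(S_g)$, $\Aut(F_n)$ or $\Out(F_n)$, with $g$ or $n$ sufficiently large. No algorithm decides, given a finite subset of $\G$ generating a subgroup $P$, whether $\wh P\to\wh\G$ is an isomorphism. The same holds for surjectivity.
\end{thmA}

The problem of finding proper subgroups with the same profinite completion goes back to Grothendieck \cite{Gro}. Platonov and Tavgen \cite{PT} found finitely generated examples in a product of two free groups. These are fibre products over a group $Q$ with $\wh Q=1$ and $H_2(Q,\Z)=0$. Their idea was developed by Bass and Lubotzky \cite{BL}, and by Bridson and Grunewald \cite{BG}, who obtained finitely presented examples. Together with the use of universal central extensions to arrange that $H_2(Q,\Z)=0$, it drives \cite{BW}, and it is our starting point. For recent work on such subgroups see \cite{BRS,JL,FF,NB}. Typically the ambient group is a direct product, or is manufactured by a Rips construction. To our knowledge, neither rigidity nor its failure was known for any of the groups in Theorem \ref{t:main}.

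It is well known that mapping class groups contain fibre products (see \cite{Br2}, for example). The difficulty is to make a fibre product, which lies in the stabiliser of a curve, control the finite quotients of a subgroup that is dense in all of $\G$. We do this by sliding the two feet of a handle around the surface. The feet multiply the value of $\rho$ on the handle on the left and on the right, so a fibre product appears in the stabiliser of $\rho$. Each finite quotient of $P$ then extends over the group of slides, and a presentation of $\G$ allows us to extend it over $\G$.

Several of the supporting arguments have precedents. Lemma \ref{l:spread} is a discrete analogue of the step in Popa's proof of cocycle superrigidity \cite{Po} that passes from a weakly mixing subgroup to its normaliser. Working first modulo the centre is modelled on the solution of the congruence subgroup problem in \cite{BMS}, and controlling finite quotients through the action on a point-pushing subgroup is an idea of Asada \cite{As}. The action of the mapping class group on homomorphisms to a fixed group, and its stabilisers, were studied in \cite{DT,Pu}.

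\section{Reducing Theorems \ref{t:main} and \ref{t:alg} to Theorem \ref{t:tech}}

\subsection{A choice of $Q$}

\begin{lemma}\label{l:Q}
There is an infinite, finitely presented group $Q$ with $\wh Q=1$ and $H_2(Q,\Z)=0$ that contains four elements, any two of which generate it.
\end{lemma}

\begin{proof}
Thompson's group $V$ is infinite, simple and finitely presented \cite{CFP}, and each of its non-trivial elements belongs to a generating pair \cite{DH}. Choose a generating pair $u,v$ with $v$ of order $3$. Any two of $u,v,uv,uv^2$ generate $V$.

Let $Q$ be the universal central extension of $V$. It is finitely presented, it has no non-trivial finite quotients, and $H_1(Q,\Z)=H_2(Q,\Z)=0$; see \cite[\S5]{Mi} and \cite[\S3]{BW}. A subgroup of $Q$ that maps onto $V$ contains $[Q,Q]=Q$. So any lifts of the four elements will do.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
The group of Lemma \ref{l:Q} satisfies hypothesis (a) of Theorem \ref{t:tech} with $k=1$, and hypothesis (b) for every $n\ge4$. The resulting subgroup $P$ has $\wh P\cong\wh\G$. It stabilises $\ker\rho$, whose orbit is infinite, so it has infinite index.

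In the range under consideration, neither $\Mod(S_g)$ nor $\Out(F_n)$ is isomorphic to a proper subgroup of itself \cite{IM,FH}. This proves (3) for these groups. For $n\ge4$, every subgroup of order $2^nn!$ in $\Aut(F_n)$ is the group of signed permutations of some basis \cite{WZ}. If $P$ were isomorphic to $\Aut(F_n)$, it would contain such a subgroup. As $P$ fixes $\rho$, the elements of this basis would all have the same image under $\rho$, and $Q$ would be cyclic, which it is not. \qed

\subsection{Proof of Theorem \ref{t:alg}}
By \cite[Theorem B and \S5]{BW} there is a recursive sequence of finite presentations, with a fixed number $d$ of generators, for groups $Q_m$ with $H_2(Q_m,\Z)=0$ such that $\{m\mid\wh Q_m=1\}$ is not recursive. Hypothesis (a) holds if $g\ge4d+3$. Hypothesis (b) holds if $n\ge3d+1$: list the generators three times and pad with the identity. Theorem \ref{t:tech} computes generators for subgroups $P_m<\G$.

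If $\wh Q_m=1$, then $\wh P_m\to\wh\G$ is an isomorphism. Otherwise let $q$ be an epimorphism from $Q_m$ to a non-trivial finite group. The stabiliser of $\ker(q\circ\rho)$ is a proper subgroup of finite index in $\G$ that contains $P_m$, so $\wh P_m\to\wh\G$ is not surjective. \qed

\section{Criteria for extending finite quotients}

Throughout, $K$ denotes a finite group. If a group $A$ acts on a set containing a point $o$, we write $A_o$ for the stabiliser.

\subsection{Dense and full subgroups}

\begin{definition}
A subgroup $P<G$ is \emph{dense} if it lies in no proper subgroup of finite index. It is \emph{full} if it is dense and every homomorphism from $P$ to a finite group extends to $G$.
\end{definition}

Density says that $\wh P\to\wh G$ is surjective, and fullness says that it is an isomorphism. We shall use three facts without comment. Two homomorphisms $G\to K$ that agree on a dense subgroup are equal. A normal subgroup $N<G$ is dense if $\wh{G/N}=1$. If $G$ is generated by subgroups $G_i$ and each $P\cap G_i$ is dense in $G_i$, then $P$ is dense in $G$.

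\begin{lemma}\label{l:quot}
If $P$ is full in $G$ and $N$ is the normal closure in $G$ of a subset of $P$, then $PN/N$ is full in $G/N$.
\end{lemma}

\begin{proof}
Density is clear. A homomorphism $PN/N\to K$ pulls back to $P$ and then extends to $G$. The extension kills the given subset, hence kills $N$.
\end{proof}

\subsection{Fibre products}
The next result is due to Platonov and Tavgen \cite{PT}; compare \cite[Theorem 5.1]{BG}. We need to allow two different factors, so we recall the proof.

\begin{proposition}\label{p:PT}
Let $q_1:A_1\to Q$ and $q_2:A_2\to Q$ be epimorphisms from finitely generated groups to a finitely presented group, and let
$$P=\{(a_1,a_2)\in A_1\times A_2\mid q_1(a_1)=q_2(a_2)\}.$$
Then $P$ is finitely generated. If $\wh Q=1$ and $H_2(Q,\Z)=0$, then $P$ is full in $A_1\times A_2$.
\end{proposition}

\begin{proof}
Let $N_i=\ker q_i$. Take a finite subset of $P$ that projects to a generating set of each factor, and add a finite set that normally generates $N_2$ in $A_2$. The subgroup generated contains $N_2$ and maps onto $A_1$, so it is $P$.

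Now assume the further hypotheses. Then $N_1\times N_2$ is dense in $A_1\times A_2$, hence so is $P$. Let $\psi:P\to K$ be a homomorphism. Since $P$ maps onto $A_1$, the subgroup $M=N_1\cap\ker\psi$ is normal in $A_1$. The centraliser of the finite group $N_1/M$ in $A_1/M$ has finite index, so it maps onto $Q$. It is a central extension of $Q$, and it splits because $H_1(Q,\Z)=H_2(Q,\Z)=0$. Thus $A_1/M=(N_1/M)\times Q$, and $\psi|_{N_1}$ extends to a homomorphism $A_1\to\psi(N_1)$. Likewise $\psi|_{N_2}$ extends to $A_2\to\psi(N_2)$. The images commute, so we obtain $\Psi:A_1\times A_2\to K$ agreeing with $\psi$ on $N_1\times N_2$. This subgroup is dense in $P$, since the quotient is $Q$. Hence $\Psi|_P=\psi$.
\end{proof}

\subsection{Adjoining an element}

\begin{lemma}\label{l:spread}
Let $L=\<A,s\>$ act on a set $\Omega$, where $A$ is a subgroup and $s$ an element, and let $o\in\Omega$. Suppose that some subgroup $D<A$ acts transitively on $\Omega$ and satisfies $sDs^{-1}<A$.
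\begin{enumerate}
\item If $A_o$ is finitely generated, then so is $L_o$.
\item If $A_o$ is full in $A$ and $D_o$ is dense in $D$, then $L_o$ is full in $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $a\in A$ with $a^{-1}s\in L_o$, and put $L'=\<A_o,a^{-1}s\>$. Both $D$ and $D'=sDs^{-1}$ are transitive, so $A=DA_o=D'aA_o$. Therefore
$$sAL'=sDL'=D'sL'=D'aL'=AL'.$$
Thus $AL'$ is invariant under left multiplication by $L$, so $AL'=L$. It follows that $L_o=L'$.

(2) Since $L=AL_o$ and $A_o$ is dense in $A$, the subgroup $L_o$ is dense in $L$. Given $\psi:L_o\to K$, let $\Psi:A\to K$ be the extension of $\psi|_{A_o}$. The formula
$$\Phi(ap)=\Psi(a)\psi(p)\qquad(a\in A,\ p\in L_o)$$
gives a well-defined function $\Phi:L\to K$ that extends $\Psi$ and $\psi$. It satisfies $\Phi(al)=\Phi(a)\Phi(l)$ and $\Phi(lp)=\Phi(l)\Phi(p)$ for $a\in A$, $l\in L$ and $p\in L_o$. For $d\in D_o$, evaluating $\Phi(sd)$ in two ways gives
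\begin{equation}\label{e:inter}
\Psi(sds^{-1})=\Phi(s)\Psi(d)\Phi(s)^{-1}.
\end{equation}
Both sides are homomorphisms in $d$, so by density \eqref{e:inter} holds for all $d\in D$. Any $l\in L$ can be written as $dp$ with $d\in D$ and $p\in L_o$, and then
$$\Phi(sl)=\Psi(sds^{-1})\Phi(s)\psi(p)=\Phi(s)\Psi(d)\psi(p)=\Phi(s)\Phi(l).$$
The elements $x$ such that $\Phi(xl)=\Phi(x)\Phi(l)$ for all $l$ form a subgroup, which contains $A$ and $s$. So $\Phi$ is a homomorphism.
\end{proof}

\begin{remark}\label{r:eff}
In our applications $\Omega$ is a copy of $Q$, and the actions are given by explicit words. The generators in Proposition \ref{p:PT} and Lemma \ref{l:spread}(1) are then specified by equations in $Q$ and by a presentation of $Q$ on a given generating set. They can therefore be found by enumeration from any finite presentation of $Q$. This accounts for the last assertion of Theorem \ref{t:tech}.
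\end{remark}

\subsection{Normalisers and central extensions}

\begin{lemma}\label{l:norm}
Let $P$, $E$ and $L$ be subgroups of a group, with $E$ finitely generated and normalised by $L$. Suppose that $P\cap E$ is dense in $E$ and $P\cap L$ is dense in $L$. Let $\psi:P\to K$ and $\Psi:E\to K$ be homomorphisms that agree on $P\cap E$. Then for each $h\in L$ there is $p\in P\cap L$ such that
\begin{equation}\label{e:conj}
\Psi(hxh^{-1})=\psi(p)\Psi(x)\psi(p)^{-1}\quad\text{for all }x\in E.
\end{equation}
If $h\in P$, one can take $p=h$. If $\Psi':L\to K$ is a homomorphism that agrees with $\psi$ on $P\cap L$, one can arrange that $\psi(p)=\Psi'(h)$.
\end{lemma}

\begin{proof}
If $h=p\in P\cap L$, the two sides of \eqref{e:conj} agree for $x\in P\cap E$, hence for all $x\in E$. In general, $L$ acts on the finite set $\Hom(E,K)$. By density some $p\in P\cap L$ induces the same permutation as $h$ and, if $\Psi'$ is given, has the same image under $\Psi'$.
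\end{proof}

\begin{lemma}\label{l:central}
Let $G$ be a perfect group and $M<G$ a subgroup such that $H_2(M,\Z)\to H_2(G,\Z)$ is surjective. A central extension of $G$ that splits over $M$ is split.
\end{lemma}

\begin{proof}
If $Z$ is the kernel of the extension, its class lies in $H^2(G,Z)=\Hom(H_2(G,\Z),Z)$ and vanishes on the image of $H_2(M,\Z)$.
\end{proof}

\section{Sliding a handle}\label{s:slide}

We use \cite{FM} as a reference for mapping class groups. Mapping classes fix the boundary pointwise, and $T_c$ denotes the Dehn twist in a curve $c$.

\subsection{The surface}
Let $S$ be obtained from a disc by replacing $g\ge3$ small discs, arranged in a row, with one-holed tori $X_1,\dots,X_g$. Write $G=\Mod(S)$. For $i\le j$, let $S[i,j]$ be the standard subsurface with one boundary component that contains $X_i,\dots,X_j$. We identify $S[1,g]$ with $S$ and regard each $\Mod(S[i,j])$ as a subgroup of $G$.

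Choose curves $\lambda_j,\mu_j\subset X_j$ that meet once. Let $\nu_j\subset S[j,j+1]$ be the usual curve that bounds a pair of pants with $\mu_j$ and $\mu_{j+1}$, so that
$$\mu_1,\ \lambda_1,\ \nu_1,\ \lambda_2,\ \dots,\ \nu_{g-1},\ \lambda_g$$
is a chain. These curves and $\mu_2$ are the \emph{Humphries curves}. We need the following features of Wajnryb's presentation \cite{Waj}; see \cite[\S5.2]{FM}.

\begin{theorem}\label{t:waj}
The group $G$ is generated by the twists in the Humphries curves. A set of defining relations consists of the commutation relations for disjoint curves, the braid relations for curves that meet once, and two relations involving only the Humphries curves in $S[1,3]$.
\end{theorem}

We abbreviate $\lambda=\lambda_g$, $\mu=\mu_g$ and $\nu=\nu_{g-1}$, and put
$$G'=\Mod(S[1,g-1]),\qquad Y=S[g-2,g].$$
Applying the generation statement of Theorem \ref{t:waj} to $S[i,g]$ gives
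\begin{equation}\label{e:gen}
\Mod(S[i,g])=\<\Mod(S[i,g-1]),\,T_\nu,\,T_\lambda\>\qquad(i\le g-2).
\end{equation}

\subsection{The group of slides}
Cut $S$ along $\mu$ to obtain a surface $\Sigma$ with two new boundary circles $\mu^+$ and $\mu^-$. Let $\Sigma^\pm$ be obtained by capping $\mu^\pm$ with a disc, and $\bar S$ by capping both. Let $G_\Sigma$ be the image of $\Mod(\Sigma)$ in $G$. The kernel of $\Mod(\Sigma)\to G$ is generated by $T_{\mu^+}T_{\mu^-}^{-1}$, so capping induces a homomorphism $G_\Sigma\to\Mod(\bar S)$.

\begin{definition}
The \emph{group of slides} $E=E(\mu)$ is the kernel of $G_\Sigma\to\Mod(\bar S)$.
\end{definition}

The complement of $S[1,g-1]$ in $\bar S$ is an annulus, so $G'$ maps isomorphically onto $\Mod(\bar S)$. Thus
$$G_\Sigma=E\rtimes G'.$$
The curves $\nu$ and $\mu_{g-1}$ are isotopic in $\bar S$, so $T_\nu T_{\mu_{g-1}}^{-1}\in E$.

By the Birman exact sequence \cite[\S4.2]{FM}, $E$ is generated by two finitely generated subgroups $E^+$ and $E^-$. Here $E^\pm$ consists of the classes obtained by pushing the disc bounded by $\mu^\pm$ around a loop in $\Sigma^\pm$. The push is determined by the homotopy class of the loop up to a power of $T_\mu$, and $T_\mu\in E^+\cap E^-$. A push is supported near its disc and loop. Conjugating it by $h\in G'$ gives a push around the image of the loop under $h$.

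\begin{lemma}\label{l:twist}
Let $e\subset S[i,g]$ be a simple closed curve disjoint from $X_g$. There is a curve $e'\subset S[i,g]$, bounding a pair of pants with $e$ and $\mu$, such that $x=T_{e'}T_e^{-1}$ is a push of $\mu^+$ around a loop freely homotopic to $e$, and $T_e,T_{e'}\in\<x,T_\lambda\>$.
\end{lemma}

\begin{proof}
Join $e$ to $\mu^+$ by an arc in $S[i,g]$ whose interior misses $e\cup\mu\cup\lambda$, and let $e'$ be the band sum of $e$ and $\mu^+$ along this arc. In $\Sigma^+$ the curves $e$ and $e'$ bound an annulus containing the capping disc, so $x$ is a push around its core. The curve $e$ misses $\lambda$ and $e'$, while $e'$ meets $\lambda$ once. By the braid relation,
$$xT_\lambda x^{-1}=T_{e'}T_\lambda T_{e'}^{-1}=T_\lambda^{-1}T_{e'}T_\lambda.$$
Hence $T_{e'}$ and $T_e=x^{-1}T_{e'}$ lie in $\<x,T_\lambda\>$.
\end{proof}

\begin{lemma}\label{l:gen}
\begin{enumerate}
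\item For $i\le g-2$, the group $\Mod(S[i,g])$ is generated by $T_\lambda$ and $E\cap\Mod(S[i,g])$.
\item $E$ is generated by the $G'$-conjugates of $E\cap\Mod(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{l:twist}, the subgroup generated contains $\Mod(S[i,g-1])$. It also contains $T_\nu T_{\mu_{g-1}}^{-1}$, so \eqref{e:gen} applies.

(2) We have $\pi_1\Sigma^+=\pi_1S[1,g-1]*\Z$, where the second factor is generated by a loop in $X_g$ around $\mu^-$, and the first is based using an arc in $Y$. The first factor is generated by non-separating simple loops based on the boundary of $S[1,g-1]$. Up to inversion these form a single $G'$-orbit, and one of them lies in $Y$. Since $T_\mu\in\Mod(Y)$, the given conjugates generate a group containing $E^+$. The same argument applies to $E^-$.
\end{proof}

\subsection{The action on homomorphisms}
Fix a base point on $\partial S$ and a standard basis $a_1,b_1,\dots,a_g,b_g$ of $\pi_1S$, with $a_j$ and $b_j$ running around $\lambda_j$ and $\mu_j$, and with $\prod_j[a_j,b_j]$ representing $\partial S$. The group $\Mod(S[i,j])$ preserves the free factor generated by $a_i,b_i,\dots,a_j,b_j$ and fixes the other generators.

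Let $Q$ be as in Theorem \ref{t:tech}(a), with generators $z_1,\dots,z_{2k}$. For the rest of this section we only need $g\ge4k+1$. Let $W_1,\dots,W_4$ be the disjoint subsurfaces $W_i=S[(i-1)k+1,ik]$. Define $\rho:\pi_1S\to Q$ by sending the $2k$ generators belonging to each of $W_1$ and $W_3$ to $z_1,\dots,z_{2k}$, those belonging to each of $W_2$ and $W_4$ to $z_{2k},\dots,z_1$, and all other generators to $1$. Then $\rho$ kills $\partial S$, and it maps each $\pi_1W_i$ onto $Q$.

The group $G$ acts on $\Hom(\pi_1S,Q)$ by $h\cdot\sigma=\sigma\circ h_*^{-1}$. For $\omega\in Q$, let $\rho_\omega$ be the homomorphism that sends $a_g$ to $\omega$ and agrees with $\rho$ on the other generators. Put $\Omega=\{\rho_\omega\mid\omega\in Q\}$, so that $\rho=\rho_1\in\Omega$.

Each $\rho_\omega$ factors through
$$\pi_1S/\<\!\<b_g\>\!\>=\pi_1\bar S*\<a_g\>,$$
which is the fundamental group of $\bar S$ with an arc attached at the centres of the two capping discs. The group $E$ acts on this quotient, fixing $\pi_1\bar S$ pointwise. Pushing one disc around a loop multiplies $a_g$ on the left by the class of that loop or its inverse; pushing the other multiplies it on the right. Thus $E$ preserves $\Omega$, and acts through an epimorphism
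$$E\to Q\times Q,\qquad(u,v)\cdot\rho_\omega=\rho_{u\omega v^{-1}},$$
which sends $E^+$ onto $Q\times1$ and $E^-$ onto $1\times Q$, after labelling the sides of $\mu$ suitably.

\begin{proposition}\label{p:slides}
The stabiliser $E_\rho$ is finitely generated. If $\wh Q=1$, then $E_\rho$ is full in $E$.
\end{proposition}

\begin{proof}
Let $\alpha$ be an arc in $\Sigma$ from $\mu^\pm$ to some $W_i$, whose interior misses all the $W_j$. Let $D(\alpha)<E^\pm$ be the group of pushes of $\mu^\pm$ around loops in a regular neighbourhood of $\mu^\pm\cup\alpha\cup W_i$. It is finitely generated and maps onto the corresponding factor of $Q\times Q$. So it is transitive on $\Omega$, and $D(\alpha)_\rho$ is dense in $D(\alpha)$ when $\wh Q=1$.

Call a subgroup $A<E$ \emph{good} if $A_\rho$ is finitely generated and, when $\wh Q=1$, full in $A$. By repeated use of Lemma \ref{l:spread}:
\begin{itemize}
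\item[$(*)$] if $A$ is good and contains $D(\alpha)$, and $B<E$ is a finitely generated subgroup commuting with $D(\alpha)$, then $\<A,B\>$ is good.
\end{itemize}

Choose disjoint arcs $\alpha$ from $\mu^+$ to $W_1$, $\beta$ from $\mu^-$ to $W_2$, and $\beta'$ from $\mu^-$ to $W_3$. The groups $D(\alpha)$ and $D(\beta)$ commute, since their supports have disjoint interiors. The stabiliser of $\rho$ in $D(\alpha)\times D(\beta)$ is a fibre product over $Q$, and it contains the kernel of the multiplication map to $E$. By Proposition \ref{p:PT} and Lemma \ref{l:quot}, $\<D(\alpha),D(\beta)\>$ is good. Since $D(\beta')$ commutes with $D(\alpha)$, we may adjoin it by $(*)$.

Now consider the open subsets
$$U=\Sigma^+\ssm(\mu^-\cup\beta\cup W_2),\qquad U'=\Sigma^+\ssm(\mu^-\cup\beta'\cup W_3).$$
The pushes of $\mu^+$ around loops in $U$ form a finitely generated group commuting with $D(\beta)$, and those around loops in $U'$ form one commuting with $D(\beta')$. We adjoin both by $(*)$. The sets $U$ and $U'$ cover $\Sigma^+\ssm\mu^-$. Their intersection is connected, because an arc joining distinct boundary components of a connected surface does not separate it. By van Kampen's theorem, our good subgroup now contains $E^+$.

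In particular, it contains $D(\alpha)$ and $D(\alpha')$, where $\alpha'$ is an arc from $\mu^+$ to $W_2$ disjoint from $\alpha$. Repeating the previous paragraph with the two sides of $\mu$ exchanged, we adjoin $E^-$. Thus $E$ is good.
\end{proof}

\section{Proving Theorem \ref{t:tech} for mapping class groups}\label{s:mcg}

We retain the notation of Section \ref{s:slide}, and assume that $g\ge4k+3$. Then $\rho$ kills $\pi_1Y$, so $\Mod(Y)$ fixes $\rho$. Define
$$P=\<E_\rho,\,T_\lambda\><G.$$
This group is finitely generated and fixes $\rho$. In particular $P\cap E=E_\rho$. By Lemma \ref{l:gen}(1), $P$ contains $\Mod(Y)$.

\subsection{The surface with boundary}
In this subsection we assume that $\wh Q=1$, and prove that $P$ is full in $G$. We shall use the fact that $G$ and $\Mod(Y)$ are perfect, since both surfaces have genus at least $3$ \cite[\S5.1]{FM}. We also use the following case of Harer stability, in the range established by Boldsen \cite{Bo} (see \cite[\S1]{Wahl}): the map $H_2(\Mod(Y),\Z)\to H_2(G,\Z)$ is surjective.

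\begin{lemma}\label{l:dense}
$P$ is dense in $G$, and $P\cap G'$ is dense in $G'$.
\end{lemma}

\begin{proof}
The first claim holds because $E_\rho$ is dense in $E$ and $G=\<E,T_\lambda\>$.

For the second, apply Section \ref{s:slide} to $S[1,g-1]$ and the restriction of $\rho$. We obtain a group of slides $E'<G'$ for the curve $\mu_{g-1}$, such that $E'_\rho$ is dense in $E'$ and $G'=\<E',T_{\lambda_{g-1}}\>$. Choose $\tau\in\Mod(Y)$ with $\tau(\mu)=\mu_{g-1}$. Then $E'$ is contained in $\tau E\tau^{-1}$, which is the group of slides for $\mu_{g-1}$ in $S$. As $\tau\in P$, we get $E'_\rho<\tau E_\rho\tau^{-1}<P$. Also $T_{\lambda_{g-1}}\in\Mod(Y)<P$.
\end{proof}

Thus Lemma \ref{l:norm} applies to $P$, $E$ and $L=G'$.

\begin{lemma}\label{l:ab}
Every homomorphism $\chi$ from $P$ to a finite abelian group is trivial.
\end{lemma}

\begin{proof}
Since $\Mod(Y)$ is perfect, $\chi$ kills it. By Proposition \ref{p:slides}, $\chi|_{E_\rho}$ extends to $E$. The extension kills $E\cap\Mod(Y)$, and it is invariant under conjugation by $G'$ by Lemma \ref{l:norm}. So it is trivial, by Lemma \ref{l:gen}(2). Finally, $T_\lambda\in\Mod(Y)$.
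\end{proof}

\begin{proposition}\label{p:modZ}
Let $\psi:P\to K$ be an epimorphism to a finite group with centre $Z$. The induced map $\bar\psi:P\to K/Z$ extends to a homomorphism $\Theta:G\to K/Z$.
\end{proposition}

\begin{proof}
Let $\Psi_E:E\to K$ be the extension of $\psi|_{E_\rho}$, and let $t=\psi(T_\lambda)$. Then $K$ is generated by $\Psi_E(E)$ and $t$. Bars will denote reduction modulo $Z$.

Say that $f\in K$ \emph{represents} $h\in G'$ if $f$ commutes with $t$ and
$$f\,\Psi_E(x)f^{-1}=\Psi_E(hxh^{-1})\quad\text{for all }x\in E.$$
Since $G'$ commutes with $T_\lambda$, Lemma \ref{l:norm} shows that every $h\in G'$ has a representative, and that $\psi(h)$ represents $h$ if $h\in P\cap G'$. Two representatives of $h$ differ by an element that centralises $\Psi_E(E)$ and $t$, and so lies in $Z$. A product of representatives represents the product. We therefore obtain a homomorphism $\theta:G'\to K/Z$ that agrees with $\bar\psi$ on $P\cap G'$ and whose image commutes with $\bar t$.

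By construction, $\bar\Psi_E$ and $\theta$ combine to give a homomorphism
$$\Theta_\Sigma:G_\Sigma=E\rtimes G'\to K/Z.$$
The twist $T_\nu$ is the product of $T_\nu T_{\mu_{g-1}}^{-1}\in E_\rho$ and $T_{\mu_{g-1}}\in P\cap G'$. Hence $\Theta_\Sigma(T_\nu)=\bar\psi(T_\nu)$.

Every Humphries curve other than $\lambda$ is disjoint from $\mu$. Define $\Theta$ to be $\Theta_\Sigma$ on the twists in these curves, and put $\Theta(T_\lambda)=\bar t$. We check the relations of Theorem \ref{t:waj}. Those not involving $T_\lambda$ hold in $G_\Sigma$, so they are preserved. The commutation relations involving $T_\lambda$ are preserved because $\bar t$ commutes with $\theta(G')$. As $g>3$, the only other relation is the braid relation between $T_\lambda$ and $T_\nu$. It is preserved because both twists lie in $P$ and $\Theta$ agrees with $\bar\psi$ on them. So $\Theta$ defines a homomorphism on $G$.

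It remains to show that $\Theta|_P=\bar\psi$. The group $G'$ is generated by twists in Humphries curves, so $\Theta|_{G'}=\theta$. By \eqref{e:gen} with $i=g-2$, it follows that $\Theta=\bar\psi$ on $\Mod(Y)$. The subgroup of $E$ on which $\Theta$ and $\bar\Psi_E$ agree therefore contains $E\cap\Mod(Y)$. It is normalised by $G'$, since both maps turn conjugation by $h\in G'$ into conjugation by $\theta(h)$. By Lemma \ref{l:gen}(2) it is all of $E$. Thus $\Theta$ agrees with $\bar\psi$ on $E_\rho$ and on $T_\lambda$, and these generate $P$.
\end{proof}

\begin{proposition}\label{p:full}
$P$ is full in $G$.
\end{proposition}

\begin{proof}
Let $\psi:P\to K$ be a homomorphism, which we may assume to be surjective, and let $\Theta$ be given by Proposition \ref{p:modZ}. The group
$$\widetilde G=\{(h,f)\in G\times K\mid\Theta(h)=fZ\}$$
is a central extension of $G$ by $Z$. The map $p\mapsto(p,\psi(p))$ splits it over $P$, and hence over $\Mod(Y)$. By Lemma \ref{l:central} the extension is split. So $\Theta$ lifts to a homomorphism $\Psi:G\to K$. Now $p\mapsto\Psi(p)^{-1}\psi(p)$ is a homomorphism $P\to Z$, which is trivial by Lemma \ref{l:ab}. Thus $\Psi$ extends $\psi$. Density was proved in Lemma \ref{l:dense}.
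\end{proof}

\subsection{The closed surface}
Capping $\partial S$ gives an epimorphism $G\to\G=\Mod(S_g)$. We claim that the image $\bar P$ of $P$ has the properties listed in Theorem \ref{t:tech}.

Every $\rho_\omega$ kills $\partial S$, so descends to $\pi_1S_g$, and $\bar P$ fixes the conjugacy class of $\rho$. This is (1). The $\rho_\omega$ lie in one $G$-orbit and agree on $\pi_1W_1$, which maps onto $Q$. Hence, for any epimorphism $q:Q\to R$, the kernel of $q\circ\rho_\omega$ determines $q(\omega)$. This gives (2).

For (3), let $N$ be the kernel of $G\to\G$. By the Birman exact sequence, $N$ is generated by $T_{\partial S}$ and the pushes of $\partial S$ around non-separating simple loops. These pushes are conjugate to one another, up to inversion and powers of $T_{\partial S}$. So $N$ is normally generated by $T_{\partial S}$ and $T_\mu T_{e'}^{-1}$, where $e'$ is any curve that bounds a pair of pants with $\mu$ and $\partial S$. Obtain $e'$ by applying Lemma \ref{l:twist} to a curve $e$ parallel to $\partial S$. Since $\rho$ kills $e$, the push $x$ in that lemma lies in $E_\rho$. Therefore $T_{\partial S}$ and $T_{e'}$ lie in $P$, as does $T_\mu$. If $\wh Q=1$, then Proposition \ref{p:full} and Lemma \ref{l:quot} show that $\bar P$ is full in $\G$.

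This proves Theorem \ref{t:tech} in case (a). \qed

\section{Proving Theorem \ref{t:tech} for automorphisms of free groups}

In this case we can slide every generator at once, and no central extension appears. Let $x_1,\dots,x_n$ be a basis of $F_n$, and let $\rho:F_n\to Q$ send it to the given $n$-tuple. Put $G=\Aut(F_n)$, acting on $\Hom(F_n,Q)$ as before.

\subsection{Generators and relations}
Let $E_i<G$ consist of the automorphisms that fix each $x_l$ with $l\ne i$ and send $x_i$ to $ux_i^{\pm1}v$, where $u,v\in\<x_l\mid l\ne i\>$. For $j\ne i$, let $E_i^j<E_i$ be the subgroup in which $u$ and $v$ do not involve $x_j$. Note that $E_j^i$ normalises $E_i$ and commutes with $E_i^j$. Let $A_{ij}=\Aut\<x_i,x_j\>$, acting trivially on the other generators.

\begin{lemma}\label{l:pres}
The group $G$ is the quotient of the free product $E_1*\dots*E_n$ by the following relations, for $i\ne j$:
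\begin{itemize}
\item[(I)] those that express $hxh^{-1}$ as an element of $E_i$, for $x\in E_i$ and $h\in E_j^i$;
\item[(II)] those that hold in $G$ among elements of $E_i\cap A_{ij}$ and $E_j\cap A_{ij}$.
\end{itemize}
\end{lemma}

\begin{proof}
For letters $a,b\in\{x_l^{\pm1}\}$ with $a\ne b^{\pm1}$, let $e_{ab}$ be the Nielsen transformation $a\mapsto ab$. Gersten \cite{Ge} showed that, for $n\ge3$, the subgroup of index $2$ generated by the $e_{ab}$ has the following defining relations:
\begin{itemize}
\item $e_{ab}^{-1}=e_{ab^{-1}}$;
\item $[e_{ab},e_{cd}]=1$, for $a\ne c,d^{\pm1}$ and $b\ne c^{\pm1}$;
\item $[e_{ab},e_{bc}]=e_{ac}$, for $a\ne c^{\pm1}$ and a suitable commutator convention;
\item further relations, each involving Nielsen transformations from a single $A_{ij}$.
\end{itemize}
To present $G$, add the inversion $\varepsilon_i\in E_i$ of each $x_i$. The extra relations are $\varepsilon_1^2=1$, those giving the action of $\varepsilon_1$ on the $e_{ab}$, and one for each $j\neq 1$ that expresses $\varepsilon_1\varepsilon_j$ in terms of the Nielsen transformations in $A_{1j}$. Each of these relations either holds in a single $E_i$ or has one of the forms (I) and (II). Each $E_i$ is generated by the elements $e_{ab}$ and $\varepsilon_i$ that it contains. The lemma follows.
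\end{proof}

\subsection{The subgroup}
The $E_i$-orbit of $\rho$ consists of the homomorphisms that agree with $\rho$ on each $x_l$ with $l\ne i$. Identify it with $Q$ by evaluation at $x_i$. We have $E_i=(F_{n-1}\times F_{n-1})\rtimes\<\varepsilon_i\>$, and the two free factors act by left and right multiplication through epimorphisms onto $Q$. The stabiliser of $\rho$ in $F_{n-1}\times F_{n-1}$ is thus a fibre product over $Q$.

Apply Proposition \ref{p:PT}, and then Lemma \ref{l:spread} with $s=\varepsilon_i$ and with $D$ one of the two factors. We see that $(E_i)_\rho$ is finitely generated, and is full in $E_i$ if $\wh Q=1$. Any $n-2$ of the $\rho(x_l)$ generate $Q$, so the same reasoning applies to $E_i^j$. In particular $E_i^j$ is transitive on the $E_i$-orbit of $\rho$, and $(E_i^j)_\rho$ is dense in $E_i^j$ if $\wh Q=1$.

Define
$$P=\<(E_1)_\rho,\dots,(E_n)_\rho\>.$$
This group is finitely generated and fixes $\rho$. Assertion (2) of Theorem \ref{t:tech} follows as in Section \ref{s:mcg}, using the $E_1$-orbit of $\rho$. From now on we assume that $\wh Q=1$.

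\begin{proposition}\label{p:aut}
$P$ is full in $\Aut(F_n)$.
\end{proposition}

\begin{proof}
The $E_i$ generate $G$, so $P$ is dense. Given $\psi:P\to K$, let $\Psi_i:E_i\to K$ extend the restriction of $\psi$ to $P\cap E_i=(E_i)_\rho$. We must show that the $\Psi_i$ preserve the relations of Lemma \ref{l:pres}. By Lemma \ref{l:norm}, with $E=E_i$ and $L=E_j^i$,
\begin{equation}\label{e:I}
\Psi_i(hxh^{-1})=\Psi_j(h)\Psi_i(x)\Psi_j(h)^{-1}\qquad(x\in E_i,\ h\in E_j^i).
\end{equation}
This deals with (I).

For (II), let $\rho'$ be the homomorphism that kills $x_i$ and $x_j$ and agrees with $\rho$ on the other generators. Choose $h_i\in E_i^j$ and $h_j\in E_j^i$ so that $h=h_ih_j=h_jh_i$ satisfies $h\cdot\rho=\rho'$. By \eqref{e:I}, the elements $\Psi_i(h_i)$ and $\Psi_j(h_j)$ commute; let $f$ be their product. The group $A_{ij}$ fixes $\rho'$, and $h$ normalises $E_i$. So for $x\in E_i\cap A_{ij}$ we have $h^{-1}xh\in(E_i)_\rho$, and \eqref{e:I} gives
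$$f\,\psi(h^{-1}xh)f^{-1}=f\,\Psi_i(h^{-1}xh)f^{-1}=\Psi_i(x).$$
The same holds with $j$ in place of $i$. Thus the restrictions of $\Psi_i$ and $\Psi_j$ to $E_i\cap A_{ij}$ and $E_j\cap A_{ij}$ are both restrictions of the single homomorphism $x\mapsto f\psi(h^{-1}xh)f^{-1}$, defined on $hPh^{-1}$. So (II) is preserved, and $\psi$ extends to $G$.
\end{proof}

\subsection{Outer automorphisms}
Let $\rho''$ be the homomorphism that kills $x_1$ and agrees with $\rho$ on the other generators. For each $j\ne1$, choose $h_j\in E_1^j$ with $h_j\cdot\rho=\rho''$. The $h_j$ lie in a single left coset of $(E_1)_\rho<P$, so the group $P''=h_jPh_j^{-1}$ is independent of $j$. Since $h_j$ normalises $E_j$, the group $P''$ contains $(E_j)_{\rho''}$. In particular it contains the element $x_j\mapsto x_1x_jx_1^{-1}$ of $E_j$. The product of these elements, over all $j\ne1$, is conjugation by $x_1$.

It follows that $P$ contains the inner automorphism defined by a primitive element of $F_n$. Its normal closure in $G$ is the whole group of inner automorphisms. By Lemma \ref{l:quot}, the image of $P$ is full in $\Out(F_n)$. This image is finitely generated and fixes the conjugacy class of $\rho$.

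This completes the proof of Theorem \ref{t:tech}. \qed

\begin{remarks}
(1) Proposition \ref{p:full} also provides a finitely generated, full subgroup of infinite index in the mapping class group of a surface of genus $g\ge7$ with one boundary component. As this subgroup contains $T_{\partial S}$, Lemma \ref{l:quot} gives one for the surface with one puncture as well.

(2) We have not shown that $P$ is the whole stabiliser of $\rho$, and we have not found a presentation for it. Our results therefore leave open the question of whether the groups in Theorem \ref{t:main} are profinitely rigid among \emph{finitely presented}, residually finite groups.
\end{remarks}

\begin{thebibliography}{99}

\bibitem{As} M.~Asada, \emph{The faithfulness of the monodromy representations associated with certain families of algebraic curves}, J. Pure Appl. Algebra \textbf{159} (2001), 123--147.

\bibitem{BL} H.~Bass and A.~Lubotzky, \emph{Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture}, Ann. of Math. \textbf{151} (2000), 1151--1173.

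\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem{Ba} G.~Baumslag, \emph{Automorphism groups of residually finite groups}, J. London Math. Soc. \textbf{38} (1963), 117--118.

\bibitem{Bo} S.~K.~Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. \textbf{270} (2012), 297--329.

\bibitem{Br2} M.~R.~Bridson, \emph{On the subgroups of right-angled Artin groups and mapping class groups}, Math. Res. Lett. \textbf{20} (2013), 203--212.

\bibitem{Br} M.~R.~Bridson, \emph{Chasing finite shadows of infinite groups through geometry}, arXiv:2504.11684.

\bibitem{BG} M.~R.~Bridson and F.~J.~Grunewald, \emph{Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. \textbf{160} (2004), 359--373.

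\bibitem{BMRS} M.~R.~Bridson, D.~B.~McReynolds, A.~W.~Reid and R.~Spitler, \emph{Absolute profinite rigidity and hyperbolic geometry}, Ann. of Math. \textbf{192} (2020), 679--719.

\bibitem{BRS} M.~R.~Bridson, A.~W.~Reid and R.~Spitler, \emph{Absolute profinite rigidity, direct products, and finite presentability}, preprint (2023).

\bibitem{BW} M.~R.~Bridson and H.~Wilton, \emph{The isomorphism problem for profinite completions of finitely presented, residually finite groups}, Groups Geom. Dyn. \textbf{8} (2014), 733--745.

\bibitem{CFP} J.~W.~Cannon, W.~J.~Floyd and W.~R.~Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. \textbf{42} (1996), 215--256.

\bibitem{DH} C.~Donoven and S.~Harper, \emph{Infinite $\frac32$-generated groups}, Bull. London Math. Soc. \textbf{52} (2020), 657--673.

\bibitem{DT} N.~M.~Dunfield and W.~P.~Thurston, \emph{Finite covers of random $3$-manifolds}, Invent. Math. \textbf{166} (2006), 457--521.

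\bibitem{FH} B.~Farb and M.~Handel, \emph{Commensurations of $\Out(F_n)$}, Publ. Math. IH\'ES \textbf{105} (2007), 1--48.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FF} F.~Fournier-Facio, \emph{Profinite isomorphisms, stable commutator length, and fixed point properties}, arXiv:2603.12095.

\bibitem{Ge} S.~M.~Gersten, \emph{A presentation for the special automorphism group of a free group}, J. Pure Appl. Algebra \textbf{33} (1984), 269--279.

\bibitem{Gr} E.~K.~Grossman, \emph{On the residual finiteness of certain mapping class groups}, J. London Math. Soc. \textbf{9} (1974), 160--164.

\bibitem{Gro} A.~Grothendieck, \emph{Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. \textbf{2} (1970), 375--396.

\bibitem{IM} N.~V.~Ivanov and J.~D.~McCarthy, \emph{On injective homomorphisms between Teichm\"uller modular groups I}, Invent. Math. \textbf{135} (1999), 425--486.

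\bibitem{JL} A.~Jaikin-Zapirain and A.~Lubotzky, \emph{Some remarks on Grothendieck pairs}, Groups Geom. Dyn. \textbf{19} (2025), 597--616.

\bibitem{Mi} J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, Princeton University Press, 1971.

\bibitem{NB} C.-F.~Nyberg-Brodda, \emph{On profinite rigidity, Grothendieck pairs, and the second homology of some $3$-orbifold groups}, arXiv:2606.09702.

\bibitem{PT} V.~P.~Platonov and O.~I.~Tavgen, \emph{On Grothendieck's problem on profinite completions of groups}, Soviet Math. Dokl. \textbf{33} (1986), 822--825.

\bibitem{Po} S.~Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. \textbf{170} (2007), 243--295.

\bibitem{Pu} A.~Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. \textbf{23} (2023), 3417--3496.

\bibitem{Reid} A.~W.~Reid, \emph{Profinite rigidity}, Proceedings of the International Congress of Mathematicians (Rio de Janeiro, 2018), Vol.~II, 1193--1216.

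\bibitem{Wahl} N.~Wahl, \emph{Homological stability for mapping class groups of surfaces}, Handbook of Moduli, Vol.~III, International Press, 2013, 547--583.

\bibitem{Waj} B.~Wajnryb, \emph{A simple presentation for the mapping class group of an orientable surface}, Israel J. Math. \textbf{45} (1983), 157--174; errata, with J.~S.~Birman, ibid. \textbf{88} (1994), 425--427.

\bibitem{WZ} S.~Wang and B.~Zimmermann, \emph{The maximum order of finite groups of outer automorphisms of free groups}, Math. Z. \textbf{216} (1994), 83--87.

\end{thebibliography}

\end{document}
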